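\documentclass[11pt,runningheads]{llncs}
\usepackage{amsmath,amsfonts,amssymb}

\newenvironment{Proof}{\noindent{\bf Proof.} }{\hfill$\blacksquare$\bigskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\dom}{\mathrm{dom}}

\title{On the chromatic number of a random subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a graph with chromatic number $k$, and let $G_{1/2}$ be obtained from it by keeping each edge independently with probability $1/2$. Bukh asked whether the expected chromatic number of $G_{1/2}$ is always $\Omega(k/\log k)$, as it is for the complete graph. The general lower bounds previously known are $\sqrt{k}$ and $\Omega(k/\log n)$, where $n$ is the number of vertices. The latter was proved by Alon, Krivelevich and Sudakov in 1997.

We improve their bound in two ways, to $\Omega(k/(\log k+\log\log n))$ and to $\Omega(k/\log\Delta)$, where $\Delta$ is the maximum degree. This answers Bukh's question affirmatively for every graph with at most $2^{k^{O(1)}}$ vertices, and for every graph, of any order, with maximum degree $k^{O(1)}$. We do not resolve the question for the remaining graphs.
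\end{abstract}

\section{Introduction}
The classical random graph is obtained by deleting edges at random from a complete graph. The same experiment can be performed on any graph $G$. We write $G_p$ for the spanning subgraph that keeps each edge of $G$ independently with probability $p$. A basic question is how much of the chromatic number of $G$ survives.

For $G=K_k$ and $p=1/2$ the answer is $(1+o(1))k/(2\log_2k)$, by a theorem of Bollob\'as \cite{Bollobas}. Bukh \cite{Bukh,BKN} asked whether, up to a constant factor, no graph loses more.

\begin{quote}
{\bf Bukh's problem.} Is there a constant $c>0$ such that $\E[\chi(G_{1/2})]\ge ck/\log k$ for every graph $G$ with chromatic number $k\geq 3$?
\end{quote}

The difficulty is that $G$ may be enormous compared with $k$. Then $G_{1/2}$ can contain many rare configurations, such as large cliques of $G$ that lost all their edges, and a coloring is free to exploit them. In terms of $k$ alone, the best bound we know of is $\E[\chi(G_{1/2})]\ge\sqrt k$. It holds because $G_{1/2}$ and its complement in $G$ have the same distribution, and the product of their chromatic numbers is at least $k$.

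\subsection{Our Contribution}
Throughout, $G$ has $n$ vertices, maximum degree $\Delta$ and chromatic number $k\ge3$. Logarithms are natural unless a base is shown. Alon, Krivelevich and Sudakov \cite{AKS} proved that $\chi(G_{1/2})$ is typically $\Omega(k/\log n)$. Our first result reduces the dependence on $n$ exponentially.

\begin{theorem}\label{thm:order}
There is an absolute constant $c>0$ such that for every $G$ and every $p\in(0,1]$,
$$\Pr\left[\chi(G_p)\le\frac{c\,p\,k}{\log k+\log\log n}\right]<\frac1{k\log n}.$$
\end{theorem}

Our second result does not depend on $n$ at all.

\begin{theorem}\label{thm:degree}
For every $G$ and every $p\in(0,1]$,
$$\Pr\left[\chi(G_p)\le\frac{p\,k}{100\log\Delta}\right]<\frac1\Delta.$$
\end{theorem}

Both probabilities are below $1/2$, so the following is immediate.

\begin{corollary}\label{cor:Bukh}
For every $b>0$ there is $c(b)>0$ such that if $n\le2^{k^b}$ or $\Delta\le k^b$, then $\E[\chi(G_p)]\ge c(b)\,pk/\log k$ for all $p\in(0,1]$.
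\end{corollary}

For fixed $p<1$, complete graphs show that both theorems are tight up to a constant factor. The bound of \cite{AKS} gives the conclusion of Corollary~\ref{cor:Bukh} only when $n$ is polynomial in $k$.

\begin{remark}
The corollary applies to standard graphs whose chromatic number far exceeds their fractional chromatic number $\chi_f$. The $k$-chromatic Mycielski graph has fewer than $2^k$ vertices and $\chi_f=\Theta(\sqrt k)$. The $k$-chromatic shift graph on the pairs of a $2^k$-element set has fewer than $4^k$ vertices and $\chi_f\le4$. For both families the earlier general bounds give order $\sqrt k$, and Corollary~\ref{cor:Bukh} gives order $k/\log k$.
\end{remark}

\begin{remark}
Our results fall short of a complete solution of Bukh's problem. They say nothing beyond the bound $\sqrt k$ when $\log\log n$ and $\log\Delta$ both exceed $\sqrt k$. They do show that a sequence of counterexamples would need both $\Delta$ and $\log n$ to be superpolynomial in $k$.
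\end{remark}

\subsection{Related Work and Techniques}
Several special cases of the problem were known. Shinkar \cite{Shinkar} answered it for graphs with independence number $O(n/k)$. Mohar and Wu \cite{MW} proved the analogous statement for the fractional chromatic number, which settles the case $\chi_f(G)=\Omega(k)$. Berkowitz, Devlin, Lee, Reichmann and Townley \cite{BDLRT} gave a spectral lower bound. Bukh, Krivelevich and Narayanan \cite{BKN} studied the lower tail of $\chi(G_p)$ and the coloring number of $G_p$.

Our plan, notably in its use of small components, resembles the analysis of the random satisfiable process by Krivelevich, Sudakov and Vilenchik \cite{KSV}. They study assignments that have survived a list of random constraints, and so depend on the constraints in a complicated way. They control all survivors at once, by noting that survival forces many potential constraints to be absent. A peeling procedure then isolates a core, and the exceptional variables are shown to form small connected components, which are handled one at a time. The last two steps have earlier roots in \cite{AK,Beck}.

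For us the survivor is a proper $t$-coloring $\sigma$ of $G_p$, and the absent constraints are the edges of $G$ that $\sigma$ makes monochromatic. Peeling the graph of these edges leaves a core, and outside the core $\sigma$ can be refined to a proper coloring of $G$. Thus here it is the core that is exceptional. The argument of \cite{AKS} makes the core empty by a union bound over all vertex sets, at a cost of $\log n$. We allow a nonempty core and show how to color it.

For Theorem~\ref{thm:order} we repeatedly split the core into a predictable part and a \emph{spread} part, in which no fixed set is likely to lie. The splitting step is the spread approximation of Kupavskii and Zakharov \cite{KZ}, which grew out of \cite{ALWZ}. We apply it to partial colorings rather than to sets, and this is what allows it to be iterated. The predictable part is too sparse to stop the peeling. The spread parts are then handled by the Kahn--Kalai theorem of Park and Pham \cite{PP} (its fractional version \cite{FKNP} would also do).

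For Theorem~\ref{thm:degree} we bound the components of the core, and recolor almost all of each component separately. What remains is so spread that two samples of $G_p$ suffice to color it. This last step uses a fractional form of Talagrand's discrete convexity conjecture \cite{Talagrand}; see \cite{AHPT} for background. That lemma is not ours. To the best of our recollection its Fourier proof is due to Li \cite{Li}, and it is close in spirit to Friedgut's work on intersecting families \cite{Friedgut}. We include the proof, so the Park--Pham theorem is the only result that our proofs quote.

\subsection{Paper's Structure}
Section~\ref{sec:prop} collects the properties of a proper coloring of $G_p$ and deduces Theorem~\ref{thm:order} from them. Theorem~\ref{thm:degree} is proved in Section~\ref{sec:degree}. Two proofs are postponed to Sections~\ref{sec:spreadproof} and~\ref{sec:coverproof}. Section~\ref{sec:disc} discusses what is missing for the general problem.

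\section{Properties of a Proper Coloring of $G_p$}\label{sec:prop}

\subsection{Preliminaries and Techniques}
Let $V$ be the vertex set of $G$. We prove both theorems by contradiction, starting from an integer $t\ge1$ and a real number $L\ge2$ such that
\begin{equation}\label{eq:assume}
t\le L\qquad\text{and}\qquad\Pr[\chi(G_p)\le t]\ge1/L.
\end{equation}
Condition on the event $\chi(G_p)\le t$, and let $\sigma:V\to[t]$ be the lexicographically first proper coloring of $G_p$. All probabilities involving $\sigma$ refer to this conditional distribution.

For $r\in[0,1]$, an \emph{$r$-random set} contains each vertex independently with probability $r$. We denote its distribution by $\mu_r$. By a \emph{value} of a random object we always mean a value of positive probability.

\begin{definition}(spread)
A random set $X\subseteq V$ is \textbf{$\theta$-spread} if $\Pr[T\subseteq X]\le\theta^{|T|}$ for every $T\subseteq V$.
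\end{definition}

We use two facts about spread sets. The first will be applied through the following theorem.

\begin{theorem}[Park and Pham \cite{PP}]\label{thm:PP}
There is an absolute constant $K\ge1$ with the following property. Let $\mathcal F$ be a nonempty increasing family of subsets of an $n$-element set, with $n\ge2$ and $\emptyset\notin\mathcal F$, and let $\theta>0$. Suppose that $\sum_{S\in\mathcal G}\theta^{|S|}>1/2$ for every family $\mathcal G$ such that each member of $\mathcal F$ contains a member of $\mathcal G$. Then $\mu_r(\mathcal F)\ge1/2$ whenever $K\theta\log n\le r\le1$.
\end{theorem}

\begin{lemma}\label{lem:disjoint}
If $X\subseteq V$ is $\theta$-spread and $\theta\le1/(4K\log n)$, then $X$ has two values, not necessarily distinct, that are disjoint.
\end{lemma}
\begin{Proof}
We may assume that $\emptyset$ is not a value of $X$. Let $\mathcal F$ be the family of sets that contain a value of $X$. For any $\mathcal G$ as in Theorem~\ref{thm:PP},
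$$1\le\sum_{S\in\mathcal G}\Pr[S\subseteq X]\le\sum_{S\in\mathcal G}\theta^{|S|}.$$
Hence $\mu_{1/4}(\mathcal F)\ge1/2$. Place each vertex independently and uniformly in one of four classes. The expected number of classes in $\mathcal F$ is at least $2$, so in some outcome two classes contain values of $X$.
\end{Proof}

The second fact is the fractional convexity statement mentioned in the introduction. It is proved in Section~\ref{sec:coverproof}.

\begin{lemma}\label{lem:cover}
Let $0<r<1$, and let $\mathcal D$ be a family of subsets of $V$ with $\mu_r(\mathcal D)=\delta>0$. If $X\subseteq V$ is $\theta$-spread and $\theta\le\delta r$, then some value of $X$ is contained in the union of two members of $\mathcal D$.
\end{lemma}

\subsection{The Discrepancy Property}
A \emph{partial coloring} is a map $\pi:U\to[t]$, where $U=\dom\,\pi$ is a subset of $V$. It need not be proper. Let $M(\pi)$ be the graph on $U$ formed by the edges of $G$ whose ends have the same color, and let $m(\pi)$ be its number of edges. The next proposition is all that we need to know about $\sigma$.

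\begin{proposition}\label{prop:disc}
For every partial coloring $\pi$,
$$\Pr[\sigma\text{ extends }\pi]\le Le^{-p\,m(\pi)}.$$
\end{proposition}
\begin{Proof}
If $\sigma$ extends $\pi$, then no edge of $M(\pi)$ is present in $G_p$. Without conditioning, this has probability $(1-p)^{m(\pi)}\le e^{-p\,m(\pi)}$. By (\ref{eq:assume}), the conditioning multiplies probabilities by at most $L$.
\end{Proof}

\subsection{The Core Vertices}
Fix an integer $s\ge1$, whose value will be specified in each application.

\begin{definition}(core)
A nonempty set $Z\subseteq\dom\,\pi$ is \textbf{dense} for $\pi$ if every vertex of $Z$ has at least $s$ neighbors in $Z$ in the graph $M(\pi)$. The \textbf{core} of $\pi$, denoted $\core(\pi)$, is the union of all sets that are dense for $\pi$.
\end{definition}

Whether $Z$ is dense depends only on $\pi|_Z$. A nonempty core is itself dense. Every dense set satisfies
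\begin{equation}\label{eq:dense}
|Z|>s\qquad\text{and}\qquad m(\pi|_Z)\ge s|Z|/2.
\end{equation}

\begin{lemma}\label{lem:peel}
If $A\subseteq\dom\,\pi$ contains no set that is dense for $\pi$, then $\chi(G[A])\le ts$.
\end{lemma}
\begin{Proof}
The graph $M(\pi)[A]$ is $(s-1)$-degenerate, so it has a proper coloring $\tau$ with $s$ colors. The map $v\mapsto(\pi(v),\tau(v))$ is a proper coloring of $G[A]$.
\end{Proof}

Removing the whole core leaves a $ts$-colorable graph, but the core need not be spread. For example, a fixed vertex may always belong to it, each time with different monochromatic neighbors. The following proposition says that it is enough to remove a spread part of the core.

\begin{proposition}\label{prop:spread}
Assume (\ref{eq:assume}) and $\log n\le L$. Let $a\ge1$ be an integer and let $s=\lceil4(a+4)p^{-1}\log L\rceil$. Then there is a $4L^{2-a}$-spread random set $X\subseteq V$ such that $\chi(G-X)\le ts$ for every value of $X$.
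\end{proposition}

The proof is given in Section~\ref{sec:spreadproof}.

\subsection{The Components of the Core}\label{sec:comp}
In this subsection we assume (\ref{eq:assume}) with $L=\Delta$, and we set $s=\lceil14p^{-1}\log\Delta\rceil$. Note that $\Delta\ge2$ because $k\ge3$. For $T\subseteq Y\subseteq V$, let $Y(T)$ be the union of the connected components of $G[Y]$ that meet $T$.

\begin{proposition}\label{prop:comp}
Fix $C\subseteq V$ and let $Y=\core(\sigma|_C)$. For every nonempty $T\subseteq V$ and every real $h\ge1$,
$$\Pr\big[\,T\subseteq Y\text{ and }|Y(T)|\ge h\,\big]\le2^{-h}.$$
\end{proposition}
\begin{Proof}
We first count the candidates for $Y(T)$ of size $j$. These are the sets $Z\supseteq T$ with $|Z|=j$ such that every component of $G[Z]$ meets $T$. Explore $Z$ by breadth-first search from $T$, using a fixed order on $V$. For each vertex of $Z$ in turn, write down $\Delta$ bits that indicate which of its neighbors in $G$ are newly discovered vertices of $Z$, padding with zeros. The resulting string has length $\Delta j$, contains $j-|T|$ ones, and determines $Z$. Since $\Delta\ge2$, the number of candidates is at most
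$$\binom{\Delta j}{j-|T|}\le\binom{\Delta j}{j}\le(e\Delta)^j\le\Delta^{3j}.$$

Suppose that $T\subseteq Y$ and $Y(T)=Z$. Every vertex of $Z$ has at least $s$ monochromatic neighbors in $Y$, and they lie in its own component of $G[Y]$. So $Z$ is dense for $\sigma$. There are at most $t^j\le\Delta^j$ colorings of $Z$. By (\ref{eq:dense}) and Proposition~\ref{prop:disc}, the probability that $Z$ is dense is at most
$$\Delta^j\cdot\Delta\cdot e^{-psj/2}\le\Delta^{2j}\Delta^{-7j}=\Delta^{-5j}.$$
Summing over all candidates, the required probability is at most
$$\sum_{j\ge h}\Delta^{-2j}\le\tfrac43\cdot4^{-h}\le2^{-h}.$$
\end{Proof}

\begin{corollary}\label{cor:almost}
Every $C\subseteq V$ has a subset $C'$ with $|C'|\le\Delta^{-9}|C|$ and $\chi(G[C\setminus C'])\le ts$.
\end{corollary}
\begin{Proof}
Let $Y=\core(\sigma|_C)$. If $v\in Y$, then $Y(\{v\})$ is dense and so has more than $s$ vertices. By Proposition~\ref{prop:comp},
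$$\Pr[v\in Y]\le2^{-s}\le\Delta^{-14\log2}\le\Delta^{-9}.$$
Let $C'$ be a value of $Y$ whose size is at most $\E|Y|$, and apply Lemma~\ref{lem:peel}.
\end{Proof}

\subsection{Proof of Theorem \ref{thm:order}}
Let $K$ be the constant of Theorem~\ref{thm:PP}, and set
$$a=3+\lceil\log_2(16K)\rceil,\qquad c=\frac1{20(a+4)},\qquad L=k\log n,\qquad t=\left\lfloor\frac{cpk}{\log L}\right\rfloor.$$
Since $n\ge k\ge3$, we have $L\ge3$, $t\le k\le L$ and $\log n\le L$. If $t=0$ there is nothing to prove. Otherwise, suppose that the theorem fails, so that (\ref{eq:assume}) holds.

Let $s$ and $X$ be given by Proposition~\ref{prop:spread}. As $L^{a-3}\ge2^{a-3}\ge16K$,
$$4L^{2-a}\le\frac1{4KL}\le\frac1{4K\log n}.$$
By Lemma~\ref{lem:disjoint}, $X$ has two disjoint values $A$ and $B$. Both $G-A$ and $G-B$ are $ts$-colorable, and $G[A]$ is a subgraph of $G-B$. Using separate colors on $A$ and on $V\setminus A$, and the bound $s\le5(a+4)p^{-1}\log L$, we obtain
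$$k\le2ts\le10(a+4)\,ck=k/2.$$
This contradiction proves the theorem.\hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:degree}}\label{sec:degree}
Let $t=\lfloor pk/(100\log\Delta)\rfloor$. We may assume that $t\ge1$. Since $k\le\Delta+1$ and $\Delta\ge2$, we then have $t\le\Delta$ and $p\ge1/\Delta$. Suppose that the theorem fails, so that (\ref{eq:assume}) holds with $L=\Delta$. Let $s$ be as in Section~\ref{sec:comp}.

For every $C\subseteq V$, fix once and for all a set $C'$ as in Corollary~\ref{cor:almost}. Define
$$Y=\core(\sigma),\qquad X=\bigcup\{C':C\text{ is the vertex set of a component of }G[Y]\}.$$
We color $V\setminus Y$, $Y\setminus X$ and $X$ with three disjoint sets of colors.

\begin{proposition}\label{prop:two}
For every value of $X$ we have $\chi(G-X)\le2ts$.
\end{proposition}
\begin{Proof}
By Lemma~\ref{lem:peel}, $G-Y$ is $ts$-colorable. The set $Y\setminus X$ is the union of the sets $C\setminus C'$, where $C$ ranges over the components of $G[Y]$. Each of them induces a $ts$-colorable graph, and no edge of $G$ joins two of them. So $ts$ further colors suffice.
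\end{Proof}

A vertex can lie in $X$ only if a much larger set around it lies in the core. This makes $X$ far more spread than $Y$.

\begin{proposition}\label{prop:veryspread}
The set $X$ is $2^{-\Delta^9}$-spread.
\end{proposition}
\begin{Proof}
Suppose that $\emptyset\ne T\subseteq X$. Then $T\subseteq Y$, and every component $C$ of $G[Y]$ satisfies $|T\cap C|\le|C'|\le\Delta^{-9}|C|$. Summing over the components that meet $T$ gives $|Y(T)|\ge\Delta^9|T|$. By Proposition~\ref{prop:comp}, applied with $C=V$, this has probability at most $2^{-\Delta^9|T|}$.
\end{Proof}

We now use assumption (\ref{eq:assume}) a second time, through the edges that $G_p$ keeps.

\begin{proposition}\label{prop:intact}
Let $\mathcal D=\{A\subseteq V:\chi(G[A])\le t\}$ and $r=\Delta^{-\Delta}$. Then $\mu_r(\mathcal D)\ge1/\Delta$.
\end{proposition}
\begin{Proof}
Order the vertices arbitrarily and sample $G_p$, with no conditioning. Call $v$ \emph{intact} if $G_p$ contains every edge of $G$ that joins $v$ to a later vertex. These events involve disjoint sets of edges, so they are independent. Each has probability at least $p^\Delta\ge r$.

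Form a set $R$ by taking each intact vertex $v$ independently with probability $r/\Pr[v\text{ is intact}]$. Then $R$ is an $r$-random set. Every edge of $G[R]$ lies in $G_p$, because its earlier end is intact. Therefore $\Pr[R\in\mathcal D]\ge\Pr[\chi(G_p)\le t]\ge1/\Delta$.
\end{Proof}

For $\Delta\ge2$ we have $2^{-\Delta^9}\le\Delta^{-\Delta-1}\le r\mu_r(\mathcal D)$. By Lemma~\ref{lem:cover} and Proposition~\ref{prop:veryspread}, some value of $X$ is contained in the union of two members of $\mathcal D$. For this value $\chi(G[X])\le2t$. Proposition~\ref{prop:two} and the bound $s\le16p^{-1}\log\Delta$ now give
$$k\le2ts+2t\le4ts\le\frac{64\,t\log\Delta}{p}\le\frac{64}{100}\,k.$$
This contradiction proves Theorem~\ref{thm:degree}.\hfill$\blacksquare$

\section{Proof of Proposition \ref{prop:spread}}\label{sec:spreadproof}
We first describe a single splitting step, and then alternate it with peeling.

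\subsection{Extracting a Kernel}
Let $\xi$ be any random partial coloring. For a partial coloring $\pi$, write $q(\pi)=\Pr[\xi\text{ extends }\pi]$. The lemma below finds a restriction of $\xi$, its \emph{kernel}, which is not too unlikely and conditional on which the rest of the domain of $\xi$ is spread.

\begin{lemma}\label{lem:kernel}
Let $0<\gamma\le1$. There is a random partial coloring $\kappa$, which is a function of $\xi$ and a restriction of $\xi$, such that the sets $U=\dom\,\xi$ and $S=\dom\,\kappa$ satisfy the following.
\begin{enumerate}
\item[(a)] For every value $\pi$ of $\kappa$ and every $T\subseteq V$,
$$\Pr[T\subseteq U\setminus S\mid\kappa=\pi]\le(t\gamma)^{|T|}.$$
\item[(b)] For every $\beta>0$ we have $\Pr\big[q(\kappa)\le\beta\gamma^{|S|}\big]\le\beta$.
\end{enumerate}
\end{lemma}
\begin{Proof}
For a set $\mathcal R$ of values of $\xi$, write $w(\mathcal R)=\Pr[\xi\in\mathcal R]$, and let $\mathcal R_\pi$ be the set of members of $\mathcal R$ that extend $\pi$. Start with $\mathcal R$ equal to the set of all values of $\xi$, and repeat the following step while $\mathcal R\ne\emptyset$.
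\begin{quote}\it
Choose a partial coloring $\pi$ with $|\dom\,\pi|$ as large as possible subject to
\begin{equation}\label{eq:choice}
w(\mathcal R_\pi)\ge\gamma^{|\dom\,\pi|}\,w(\mathcal R).
\end{equation}
Declare $\pi$ to be the kernel of every member of $\mathcal R_\pi$, and remove $\mathcal R_\pi$ from $\mathcal R$.
\end{quote}
The empty coloring satisfies (\ref{eq:choice}), so a choice exists. Each step removes a nonempty set, so the procedure ends. No $\pi$ is chosen twice, since after its step no remaining value extends it. Hence the event $\kappa=\pi$ is exactly the event $\xi\in\mathcal R_\pi$, where $\mathcal R$ is the set at the start of the step in which $\pi$ is chosen.

To prove (a), consider this step and let $S_0=\dom\,\pi$. The claim is trivial if $T$ is empty or meets $S_0$, so assume otherwise. There are $t^{|T|}$ extensions $\pi'$ of $\pi$ to $S_0\cup T$, and by maximality each of them violates (\ref{eq:choice}). Therefore
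$$\Pr[\kappa=\pi,\ T\subseteq U]=\sum_{\pi'}w(\mathcal R_{\pi'})\le t^{|T|}\gamma^{|S_0|+|T|}w(\mathcal R)\le(t\gamma)^{|T|}w(\mathcal R_\pi).$$

To prove (b), consider the first step, if there is one, in which the chosen $\pi$ satisfies $q(\pi)\le\beta\gamma^{|\dom\,\pi|}$. Since $w(\mathcal R_\pi)\le q(\pi)$, inequality (\ref{eq:choice}) shows that $w(\mathcal R)\le\beta$ at the start of this step. Every value of $\xi$ for which the event in (b) holds still belongs to $\mathcal R$ at that time.
\end{Proof}

\subsection{Building the Spread Set}
Set $\gamma=L^{-a}$ and $\ell=\lfloor\log_2n\rfloor+1$. From $\log n\le L$ and $L\ge2$ we get $\ell\le2L$. Consider the procedure in Figure~\ref{fig:build}. All the objects it defines are functions of $\sigma$, and all the $\xi_i$ and $\kappa_i$ are restrictions of $\sigma$.

\begin{figure}[!htp]
\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}\it
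\begin{enumerate}
\item Let $U_1=\core(\sigma)$ and $\xi_1=\sigma|_{U_1}$.
\item For $i=1,\ldots,\ell$:
\begin{itemize}
\item let $\kappa_i$ be the kernel given by Lemma~\ref{lem:kernel} for the random partial coloring $\xi_i$;
\item put $S_i=\dom\,\kappa_i$ and $X_i=U_i\setminus S_i$;
\item put $U_{i+1}=\core(\kappa_i)$ and $\xi_{i+1}=\kappa_i|_{U_{i+1}}$.
\end{itemize}
\item Output $X^*=X_1\cup\cdots\cup X_\ell$.
\end{enumerate}
\end{minipage}}
\end{center}
\caption{Removing a spread part of the core}\label{fig:build}
\end{figure}

\begin{lemma}\label{lem:empty}
With probability at least $1/2$ we have $U_{\ell+1}=\emptyset$.
\end{lemma}
\begin{Proof}
Call round $i$ \emph{bad} if $|U_{i+1}|>|S_i|/2$. In a bad round $S_i$ is nonempty and $U_{i+1}$ is dense for $\kappa_i$, so (\ref{eq:dense}) gives $m(\kappa_i)\ge s|S_i|/4$.

Let $q_i(\pi)=\Pr[\xi_i\text{ extends }\pi]$. If $\xi_i$ extends $\pi$ then so does $\sigma$. By Proposition~\ref{prop:disc}, $q_i(\pi)\le Le^{-p\,m(\pi)}$ for every $\pi$. Since $ps/4\ge(a+4)\log L$, in a bad round
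$$q_i(\kappa_i)\le L\cdot L^{-(a+4)|S_i|}=L^{1-4|S_i|}\gamma^{|S_i|}\le L^{-3}\gamma^{|S_i|}.$$
By Lemma~\ref{lem:kernel}(b), each round is bad with probability at most $L^{-3}$. The probability that some round is bad is therefore at most $\ell L^{-3}\le2L^{-2}\le1/2$.

If no round is bad, then $|U_{i+1}|\le|S_i|/2\le|U_i|/2$ for all $i$, and so $|U_{\ell+1}|\le n/2^\ell<1$.
\end{Proof}

\begin{lemma}\label{lem:colorable}
If $U_{\ell+1}=\emptyset$, then $\chi(G-X^*)\le ts$.
\end{lemma}
\begin{Proof}
By Lemma~\ref{lem:peel}, it suffices to rule out a set $Z\subseteq V\setminus X^*$ that is dense for $\sigma$. Such a set lies in $U_1$. If $Z\subseteq U_i$, then $Z\subseteq S_i$, because $Z$ avoids $X_i$. Then $Z$ is dense for $\kappa_i$, and hence $Z\subseteq U_{i+1}$. By induction $Z\subseteq U_{\ell+1}=\emptyset$, whereas dense sets are nonempty.
\end{Proof}

\begin{lemma}\label{lem:union}
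The set $X^*$ is $(\ell t\gamma)$-spread.
\end{lemma}
\begin{Proof}
Fix $T\subseteq V$ and an ordered partition $T=T_1\cup\cdots\cup T_\ell$ into possibly empty parts. Let $E_i$ be the event that $T_j\subseteq X_j$ for all $j\ge i$, and let $E_{\ell+1}$ be the sure event.

The kernel $\kappa_i$ records colors as well as vertices, so it determines $\xi_{i+1}$. In turn, $\xi_{i+1}$ determines all later rounds. Thus $E_{i+1}$ is determined by $\kappa_i$. Conditioning on $\kappa_i$ and using Lemma~\ref{lem:kernel}(a), we get
$$\Pr[E_i]\le(t\gamma)^{|T_i|}\Pr[E_{i+1}].$$
Hence $\Pr[E_1]\le(t\gamma)^{|T|}$. If $T\subseteq X^*$, then $E_1$ holds for one of the $\ell^{|T|}$ ordered partitions of $T$, and the lemma follows.
\end{Proof}

Finally, let $X$ be distributed as $X^*$ conditioned on $U_{\ell+1}=\emptyset$. By Lemma~\ref{lem:colorable}, every value of $X$ satisfies $\chi(G-X)\le ts$. By Lemmas~\ref{lem:empty} and~\ref{lem:union}, and since $\ell\le2L$ and $t\le L$, every nonempty $T$ satisfies
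$$\Pr[T\subseteq X]\le2(\ell t\gamma)^{|T|}\le(2\ell t\gamma)^{|T|}\le(4L^{2-a})^{|T|}.$$
This proves Proposition~\ref{prop:spread}.\hfill$\blacksquare$

\section{Proof of Lemma \ref{lem:cover}}\label{sec:coverproof}
For $v\in V$ and $A,U\subseteq V$, put
$$\varphi_v(A)=\frac{\mathbf 1[v\in A]-r}{\sqrt{r(1-r)}},\qquad\varphi_U=\prod_{v\in U}\varphi_v.$$
The functions $\varphi_U$ form an orthonormal basis of $L^2(\mu_r)$. Let $f$ be the indicator function of $\mathcal D$, with coefficients $\hat f(U)$ in this basis. Then $\hat f(\emptyset)=\delta$ and $\sum_U\hat f(U)^2=\delta$.

Set $\lambda=(1-r)/r$. If $v\notin A\cup B$, then $\varphi_v(A)\varphi_v(B)=1/\lambda$. Let $Z$ be a set that is not contained in the union of any two members of $\mathcal D$. Then for all $A,B\subseteq V$,
$$f(A)f(B)\prod_{v\in Z}\big(1-\lambda\varphi_v(A)\varphi_v(B)\big)=0.$$
Expand the product and average over independent $r$-random sets $A$ and $B$. This gives $\sum_{U\subseteq Z}(-\lambda)^{|U|}\hat f(U)^2=0$, and therefore
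$$\delta^2\le\sum_{\emptyset\ne U\subseteq Z}\lambda^{|U|}\hat f(U)^2.$$

If the lemma fails, this inequality holds for every value $Z$ of $X$. Note that $\lambda\theta\le(1-r)\delta<\delta\le1$. Taking the expectation over $X$ yields
$$\delta^2\le\sum_{U\ne\emptyset}(\lambda\theta)^{|U|}\hat f(U)^2\le\lambda\theta\,\delta<\delta^2,$$
a contradiction.\hfill$\blacksquare$

\section{Discussion}\label{sec:disc}
Bukh's problem remains open for graphs in which both $\Delta$ and $\log n$ are superpolynomial in $k$. The dependence on $n$ in Theorem~\ref{thm:order} enters twice, through the number of rounds in Figure~\ref{fig:build} and through Lemma~\ref{lem:disjoint}. The second occurrence cannot be removed by an argument about spread sets alone, even if one allows any bounded number of values in place of two. Indeed, for every $\theta>0$ and every $j$ there is a $\theta$-spread set any $j$ of whose values have a common element.

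This follows by iterating a construction of the kind familiar from the sunflower problem (see \cite{ALWZ}). For $j=1$, take a uniformly random singleton in a large set. Given an example for $j$ on $N$ points, with parameter $\theta\le1$, take at least $\theta^{-N}$ disjoint copies of its ground set. Include one uniformly chosen copy entirely, and an independent sample in each of the others. The result contains a given set $T$ with probability at most $(1+|T|)\theta^{|T|}\le(2\theta)^{|T|}$. Any $j+1$ of its values meet inside the copy that the first one contains entirely.

The proof of Theorem~\ref{thm:degree} avoids this obstacle in two ways: it recolors different components independently, and it uses the edges that $G_p$ keeps as well as those it loses. It would be interesting to find a substitute for the first of these when the degrees are unbounded. A natural next question is whether $\Delta$ can be replaced in Theorem~\ref{thm:degree} by the degeneracy of $G$.

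\end{document}
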